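\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\w}{\wedge}
\newcommand{\p}{\partial}
\newcommand{\tb}{\textbf}

\begin{document}
\sloppy

\begin{center}
{\LARGE Sharp rigidity of CR submanifolds in spheres}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1pc}

\noindent \tb{Abstract}$\;\,$
Let $M$ be a connected strictly pseudoconvex CR manifold of CR dimension $n\geq 2$.
We prove that two smooth CR immersions of $M$ into spheres are congruent whenever their
second fundamental forms have rank less than $n$. In particular, rigidity holds in every
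codimension less than $n$. This bound is optimal, and it replaces the bound $n/2$ of
Ebenfelt, Huang and Zaitsev.

We also prove that a linearly full CR submanifold is 1-rigid under all CR deformations if
its second fundamental form is Bochner rigid or has rank less than $n$. This removes from
a theorem of S.~H.~Wang both the restriction to type preserving deformations and the
hypotheses on the higher fundamental forms. His rigid neighborhood theorem is extended
as well.

\vspace{1pc}

\noindent \tb{MS classification:} 32V30, 53B25, 32H02

\vspace{1pc}

1. CR submanifolds

\quad\quad 1.1 Fundamental forms

\quad\quad 1.2 Restriction to a Segre variety

2. Gau\ss\ equation

3. Bonnet theorem

4. Rigidity of CR submanifolds

\quad\quad 4.1 CR 1-rigidity

\quad\quad 4.2 Local rigidity

\quad\quad 4.3 Global rigidity

5. Whitney submanifold and other examples

6. Proof of Example \ref{grass}

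\begin{center}
\tb{\large Introduction}
\end{center}

Let $\Sigma^m$ be the unit sphere in $\C^{m+1}$, and let $f: M\to\Sigma^m$ be a CR
immersion of a manifold of CR dimension $n$. The rigidity problem asks when the CR
structure of $M$ determines $f$ up to an automorphism of $\Sigma^m$. When $M$ is itself
a sphere, this is so in codimension $m-n<n$ by the work of Faran and Huang [Fa][Hu1], and
the Whitney map is a counterexample in codimension $n$. Much more is now known for
spherical $M$; see [HJ], and the recent preprint [WYZ] on the gap conjecture.

For general $M$ the known range has been half as long. Webster proved rigidity in
codimension one for $n\geq 3$ [We]. Ebenfelt, Huang and Zaitsev proved it in codimension
less than $n/2$, and more generally for two immersions whose codimensions add up to less
than $n$ [EHZ1][EHZ2]. In the first case beyond this range, $n=2$ and $m=3$, Ebenfelt and
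Minor showed that there are at most two congruence classes, and only one under a curvature
condition [EM]. In high codimension, bounds on the ranks of the fundamental forms confine
the image to an affine subspace [JY][Eb]. Wang [Wa] considered submanifolds all of whose
fundamental forms have an algebraic property called Bochner rigidity. He proved that they
are 1-rigid, that is rigid to first order, under the CR deformations which preserve the
ranks of all these forms, and he obtained a corresponding local rigidity theorem.

The purpose of this paper is to find the optimal range, and to show that only the second
fundamental form needs to be controlled. The main result is \tb{Theorem \ref{main}}:
\emph{two CR immersions of $M$ into spheres, of any codimensions, are congruent if their
second fundamental forms have rank less than $n$.} In particular \emph{every CR immersion
of codimension less than $n$ is rigid}, \tb{Corollary \ref{codim}}, and the second
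congruence class left open in [EM] does not exist. The infinitesimal counterpart is
\tb{Theorem \ref{onerig}}: \emph{a linearly full CR immersion whose second fundamental
form is Bochner rigid, or has rank less than $n$, is 1-rigid under all CR deformations.}
This contains the main theorem of [Wa]. The local rigidity theorem of [Wa] is likewise
freed from all conditions on the higher fundamental forms, \tb{Theorem \ref{local}}.

The proofs run as follows. Two immersions give two defining functions of $M$. The complex
Hessian of the logarithm of their ratio is a Hermitian form $q$ on $T^{1,0}M$, and the
second fundamental forms $H$, $\tilde H$ satisfy the Gau\ss\ equation
\[ |\tilde H|^2-|H|^2=q\,|z|^2 . \]
The bound $n/2$ comes from Huang's lemma [Hu1], by which the right hand side has rank at
least $n$ unless $q=0$. We count its positive and negative eigenvalues separately. This
gives $q=0$ when both ranks are at most $n-2$, and leaves a short list of exceptional $q$
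in rank $n-1$. Most of the work goes into excluding these. Exceptional $q$ do occur for
immersions into the unit sphere of $\ell^2$, so the argument has to use the finite
dimension of the target.

In \tb{Section 1} the comparison of two immersions is reduced to one identity of formal
power series. \tb{Section 2} treats the algebra of the Gau\ss\ equation. In
\tb{Section 3} we show that $q=0$ implies congruence, unless a second fundamental form has
the largest possible rank. The rigidity theorems are proved in \tb{Section 4}.
\tb{Section 5} shows that their hypotheses are needed, and includes a nonspherical $M$
which is not rigid in codimension $n$. In \tb{Section 6} we prove that all fundamental
forms of all Pl\"ucker embeddings are Bochner rigid, as was expected in [Wa].

Throughout, manifolds and maps are $C^\infty$, and $M$ is a connected strictly
pseudoconvex CR manifold of dimension $2n+1$ with $n\geq 2$. We do not attempt to lower
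the regularity. Immersions into spheres of different dimensions are compared through the
linear inclusion of the smaller sphere in the larger.

\section{CR submanifolds}

\subsection{Fundamental forms}

Give $\C^{m+1,1}$ the Hermitian product
$\la Z,W\ra=-Z^0\bar W^0+\sum_{A=1}^{m+1}Z^A\bar W^A$. Then $\Sigma^m$ is the set of null
lines, and its automorphisms are induced by $\mathrm U(m+1,1)$. Two maps into $\Sigma^m$
are \emph{congruent} if they differ by such an automorphism. A \emph{lift} of a CR
immersion $f: M\to\Sigma^m$ is a local CR map $Z$ into $\C^{m+1,1}\setminus\{0\}$ with
$[Z]=f$, for instance $Z=(1,f)$. We call $f$ \emph{linearly full} if the values of $(1,f)$
span $\C^{m+1,1}$.

Put $V=T^{1,0}M$. Let $E_l(p)$ be spanned by $Z(p)$ and the derivatives of $Z$ at $p$
along at most $l$ sections of $V$. Differentiating $\la Z,Z\ra=0$ gives
$E_l\subset E_0^\perp$, and the product is positive definite on $E_0^\perp/E_0$. Thus a
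lift determines Hermitian metrics on $V\simeq E_1/E_0$ and on each $E_l/E_{l-1}$.

\begin{definition}
The $l$-th fundamental form $F^l: S^lV\to E_l/E_{l-1}$ is given by
$F^l(L_1,\dots,L_l)=L_1\cdots L_lZ \bmod E_{l-1}$. Its \emph{rank} is
$r_l=\dim E_l/E_{l-1}$. The \emph{nullity} of $F^2$ is
$\nu=\dim\{v\in V \mid F^2(v,\cdot)=0\}$.
\end{definition}
The $r_l$ are the type numbers of [Wa]. Clearly $r_2\leq m-n$ and $r_2\leq n(n+1)/2$.
By semicontinuity, $r_2$ and $\nu$ are locally constant on a dense open subset of $M$.

Composing $f$ with a linear projection realizes $M$ locally as a real hypersurface in
$\C^{n+1}$. We use two standard facts [BER]. First, a CR function extends off $M$ so that
its $\bar\p$ vanishes to infinite order along $M$. The extension is unique up to a
function vanishing to infinite order along $M$, and its Taylor series at each point of $M$
is a formal holomorphic series. CR functions will always be so extended. Second, a CR
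function that vanishes on a nonempty open subset of $M$ vanishes on $M$. This is a
consequence of Lewy's extension theorem, and we refer to it as unique continuation.

The function $K=\la Z,Z\ra$ vanishes on $M$, and its complex Hessian is positive on $V$.
Hence $K$ is a defining function of $M$. If $g$ is a second CR immersion, with lift
$\tilde Z$, then
\begin{equation}\label{pair}
\tilde K=\la\tilde Z,\tilde Z\ra=e^uK
\end{equation}
for a smooth real function $u$.

An \emph{infinitesimal CR deformation} of $f$ is a CR map $\dot Z: M\to\C^{m+1,1}$ with
$\mathrm{Re}\,\la\dot Z,Z\ra=0$ on $M$, where $Z=(1,f)$. In this case
\begin{equation}\label{inf}
\dot K=2\,\mathrm{Re}\,\la\dot Z,Z\ra=uK
\end{equation}
for a smooth real function $u$. The deformation is \emph{trivial} if $\dot Z=XZ+hZ$ with
$X\in\mathfrak u(m+1,1)$ and $h$ a CR function.

\begin{definition}
$f$ is \emph{1-rigid} if all its infinitesimal CR deformations are trivial.
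\end{definition}
The velocity $(0,\dot f)$ of any smooth family $f_s$ of CR immersions of $M$ with $f_0=f$
is an infinitesimal CR deformation. If $f$ is 1-rigid, then $f_s=\exp(sX)f+O(s^2)$ for
some $X$. This is the 1-rigidity of [Wa], with no restriction on the type of $f_s$.

\begin{definition}
In either situation \eqref{pair} or \eqref{inf}, $q$ denotes the restriction of the
complex Hessian of $u$ to $V$.
\end{definition}
A change of lifts adds to $u$ a term $h+\bar h$ with $h$ a CR function, and so does not
change $q$. Congruent pairs and trivial deformations have $q=0$. For a map between
spheres, compared with the linear embedding, $q$ is up to normalization the Hermitian part
of the CR Ahlfors tensor of Lamel and Son [LS], and its rank is Huang's geometric rank
[Hu2].

\subsection{Restriction to a Segre variety}

In formal series, $z=(z_1,\dots,z_n)$ and $\bar z$ are independent variables. For vector
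valued series in $z$ we write
\[ \la\phi,\psi\ra=\sum_a\phi^a\,\overline{\psi^a},\qquad |\phi|^2=\la\phi,\phi\ra,\qquad
\gamma(\phi,\psi)=\la\phi,\psi\ra+\la\psi,\phi\ra . \]
The homogeneous part of $\phi$ of degree $j$ is $\phi_j$, and $O(j)$ stands for terms of
degree at least $j$. The \emph{lowest term} of a nonzero series is its first nonzero
homogeneous part. Since $n\geq2$, the polynomial $|z|^2$ is irreducible.

Fix $p\in M$. Its formal Segre variety $S$ is the formal complex hypersurface
\[ K(\,\cdot\,,\bar p)=\la Z,Z(p)\ra=0 . \]
It does not depend on the defining function, and its tangent space is $V_p$. Restriction
to Segre varieties is a classical device for maps into spheres [Fa][Hu1].

Let $T$ be spanned by the vectors $\p^\beta Z(p)$, $|\beta|\leq1$, the derivatives being
taken in $\C^{n+1}$. It contains $E_1(p)$ and, since $\p K\neq0$, a vector not orthogonal
to $Z(p)$. So $T$ has signature $(n+1,1)$, $T^\perp$ is positive definite, and
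$T\cap Z(p)^\perp=E_1(p)$. Choose orthonormal vectors $e_1,\dots,e_n\in E_1(p)$. Then
\begin{equation}\label{graph}
Z|_S=\kappa\,\Big(Z(p)+\sum z_je_j+\phi(z)\Big),
\end{equation}
where $\kappa(p)=1$, the $z_j$ are formal coordinates on $S$, and $\phi=O(2)$ takes values
in $T^\perp$. Replacing $e_j$ by $e_j-c_jZ(p)$ divides $z$ and $\phi$ by $1+\sum c_jz_j$.

\begin{lemma}\label{const}
We have $2\phi_2(z)=F^2_p(z,z)$. Let $A$ be the span of the components of $\phi_2$.

\emph{(a)} Suppose $r_2$ is constant near $p$. Then every constant coefficient operator
$\sum b_{ij}\p_i\p_j$ that annihilates $\phi_2$ is the value at $0$ of a formal operator
$\sum b_{ij}(z)\p_i\p_j$ that annihilates $\phi$. If $C$, of degree $j$, is the lowest
term of a linear combination of components of $\phi$, then all derivatives of $C$ of order
$j-2$ lie in $A$.

\emph{(b)} Suppose $\nu$ is constant near $p$. Then every constant vector field that
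annihilates $\phi_2$ is the value at $0$ of a formal vector field $D$ with
$D\,\p_j\phi=0$ for all $j$.
\end{lemma}
\emph{Proof}.$\;$ Given a smooth function on $M$, extend it, take its Taylor series at
$p$, set the antiholomorphic variables equal to $\bar p$, and restrict the holomorphic
ones to $S$. Since $K$ is sent to $0$, this defines a ring homomorphism $\sigma$ into
$\C[[z]]$, and $\sigma(Z)=Z|_S$. A frame $L_i$ of $V$ extends to $(1,0)$ vector fields
with $L_iK=0$. Hence $\sigma\circ L_i=\hat L_i\circ\sigma$ for a formal frame $\hat L_i$
on $S$ that agrees with $L_i$ at $p$. This gives the first assertion.

Consider the array of the coordinates of
\[ Z\w L_1Z\w\dots\w L_nZ\w L_iL_jZ . \]
As a matrix with rows indexed by $(i,j)$ it has rank $r_2$. As a matrix with rows indexed
by $i$ it has rank $n-\nu$. If one of these ranks is constant near $p$, the larger minors
vanish, and so do their images under $\sigma$. A matrix over $\C[[z]]$ whose minors of
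size greater than its rank at $0$ all vanish is equivalent to a constant matrix. Every
relation among its rows at $0$ therefore extends to a relation over $\C[[z]]$.

Up to a unit factor, the image of our array is tensorial in $\hat L_i,\hat L_j$ and is
unchanged by rescaling $Z|_S$. We may thus use the frame $\p_i$ and drop $\kappa$. The
relations among the rows are then those among the $\p_i\p_j\phi$. This proves (b) and the
first part of (a). Taking lowest terms, we see that each constant operator
$\sum b_{ij}\p_i\p_j$ annihilating $A$ annihilates $C$, and hence the derivatives of $C$.
This proves the rest of (a). $\square$

The last statement in (a) is Cartan's prolongation property of fundamental forms [GH].

\begin{lemma}\label{normal}
\emph{(a)} For a pair $f,g$, the series $\phi,\psi$ attached to them by \eqref{graph} can
be chosen so that
\begin{equation}\label{segre}
|z|^2+|\psi|^2=a\,(|z|^2+|\phi|^2),
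\end{equation}
where $a=1+q_p+O(3)$ and $a(z,0)=a(0,\bar z)=1$. We remain free to divide $z,\phi,\psi$
simultaneously by $1+\sum c_jz_j$.

\emph{(b)} For an infinitesimal CR deformation there is a $T^\perp$-valued series
$\dot\phi=O(2)$ with
\begin{equation}\label{dsegre}
\gamma(\phi,\dot\phi)=\dot a\,(|z|^2+|\phi|^2),
\end{equation}
where $\dot a=q_p+O(3)$ and $\dot a(z,0)=\dot a(0,\bar z)=0$.
\end{lemma}
\emph{Proof}.$\;$ We work with Taylor series at $p$. Put $h=u(\,\cdot\,,\bar p)-u(p)/2$.

(a) Replace $\tilde Z$ by $e^{-h}\tilde Z$. This formal rescaling affects neither $q_p$
nor the validity of \tb{Lemma \ref{const}}. Now $u$ has no pure terms, so
$\tilde K-K=O(3)$. The vectors $\p^\beta\tilde Z(p)$, $|\beta|\leq1$, therefore have the
same Gram matrix as the $\p^\beta Z(p)$, and we may make them equal by an element of
$\mathrm U(m+1,1)$. Differentiate \eqref{pair} at most once in the antiholomorphic
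variables, set these equal to $\bar p$, and restrict to $S$. We get
\[ \la\tilde Z|_S,\p^\beta Z(p)\ra=\la Z|_S,\p^\beta Z(p)\ra,\qquad|\beta|\leq1 . \]
So $Z|_S$ and $\tilde Z|_S$ have the same component in $T$. They have the form
\eqref{graph} with the same $\kappa$ and $z$, for any choice of the $e_j$. Restricting
\eqref{pair} to $S\times\bar S$ gives \eqref{segre}.

(b) Replace $\dot Z$ by $\dot Z-hZ$. Then $u$ has no pure terms and $\dot K=O(3)$. Since
$T$ is nondegenerate, the map $\p^\beta Z(p)\mapsto\p^\beta\dot Z(p)$, $|\beta|\leq1$,
extends to some $X\in\mathfrak u(m+1,1)$. Subtracting $XZ$ leaves $\dot K$ unchanged and
makes $\dot Z=O(2)$. Differentiating \eqref{inf} as in (a) shows $\dot Z|_S\perp T$. Put
$\dot\phi=\kappa^{-1}\dot Z|_S$. $\square$

\section{Gau\ss\ equation}

The terms of bidegree $(2,2)$ in \eqref{segre} and \eqref{dsegre} are
\begin{equation}\label{gauss}
|\psi_2|^2-|\phi_2|^2=q\,|z|^2,\qquad\qquad\gamma(\phi_2,\dot\phi_2)=q\,|z|^2 .
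\end{equation}
The first is the difference of the Gau\ss\ equations of $f$ and $g$ [EHZ1], and the second
is its linearization [Wa]. A real polynomial of bidegree $(2,2)$ is a Hermitian form on
$S^2\C^n$. The rank of a vector valued form $H$ is the dimension of the span of its
components.

\begin{definition}\textnormal{[Wa]}
A vector valued form $H$ of degree $l$ is \emph{Bochner rigid} if, for vector valued forms
$P$ of degree $l$, $\gamma(H,P)$ is divisible by $|z|^2$ only when it is zero.
\end{definition}

Regard a quadratic $H$ as a linear map on $S^2\C^n$. The forms $\gamma(H,P)$ are exactly
the Hermitian forms whose restriction to $\ker H$ is zero. In particular they have at most
$\mathrm{rank}\,H$ eigenvalues of each sign. Moreover, $H$ is Bochner rigid if and only if
the linear map $q\mapsto(q|z|^2)|_{\ker H}$ is injective. So Bochner rigidity is an open
condition among forms of a given rank, and it implies $\mathrm{rank}\,H<n(n+1)/2$.

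\begin{example}\label{grass}
Let $M\subset\Sigma^m$ be the inverse image under the Hopf map of the Pl\"ucker embedding
of a Grassmannian $Gr(a,\C^{a+b})$, $2\leq b\leq a$. Then every fundamental form $F^l$,
$l\geq2$, of $M$ is Bochner rigid.
\end{example}
The cases $b=2,3$ are in [Wa]. The proof is given in \tb{Section 6}.

\begin{lemma}\label{sign}
Let $q\neq0$ be a Hermitian form on $\C^n$ such that $q|z|^2$ has fewer than $n$ positive
and fewer than $n$ negative eigenvalues. Then there are unitary coordinates
$z=(x,y,t)\in\C^k\times\C^k\times\C^{n-2k}$ in which
\[ q=\lambda\,(|x|^2-|y|^2),\qquad\lambda>0, \]
and either $k=1$, or $k=2$ and $n=4$. In both cases $q|z|^2$ has exactly $n-1$ eigenvalues
of each sign.
\end{lemma}
\emph{Proof}.$\;$ Write $q=\sum\lambda_i|z_i|^2$ with $\lambda_1\geq\dots\geq\lambda_n$.
Then
\[ q|z|^2=\sum_i\lambda_i|z_i^2|^2+\sum_{i<j}(\lambda_i+\lambda_j)|z_iz_j|^2, \]
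so we must count the signs of the numbers $\lambda_i+\lambda_j$, $i\leq j$. If
$\lambda_1+\lambda_n>0$, all $n$ numbers $\lambda_1+\lambda_j$ are positive. The case
$\lambda_1+\lambda_n<0$ is excluded in the same way. Thus
$\lambda_1=-\lambda_n=\lambda>0$.

Let $k,l$ be the multiplicities of $\lambda,-\lambda$, and let $s=n-k-l$. By symmetry
assume $k\geq l$. At least $k(k+1)/2+ks$ of the sums are positive, and this number is at
most $k+l+s-1$. Hence
\[ (k-1)\Big(\frac k2+s\Big)\leq l-1\leq k-1 . \]
If $k\geq2$, this forces $k=l=2$ and $s=0$. If $k=l=1$, the sums involving $\lambda_1$ or
$\lambda_n$ already supply $n-1$ numbers of each sign, so $\lambda_j=0$ for $1<j<n$.
$\square$

It follows that every quadratic $H$ of rank at most $n-2$ is Bochner rigid. We also
recover the following case of Huang's lemma for quadratic $H$:
\begin{equation}\label{huang}
0<\mathrm{rank}\,H<n\quad\Longrightarrow\quad|z|^2\ \mbox{does not divide}\ |H|^2 .
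\end{equation}

We fix some notation for the exceptional forms $q=|x|^2-|y|^2$ of \tb{Lemma \ref{sign}}.
We have
\[ q\,|z|^2=|\xi|^2-|\eta|^2, \]
where $\xi$ and $\eta$ each have $n-1$ components:
\begin{align*}
\xi&=(x^2,\,xt), & \eta&=(y^2,\,yt) &&\mbox{if } k=1,\\
\xi&=(x_1^2,\,\sqrt2\,x_1x_2,\,x_2^2), & \eta&=(y_1^2,\,\sqrt2\,y_1y_2,\,y_2^2)
&&\mbox{if } k=2.
\end{align*}
For $j\geq2$ let $\X_j$ be the space of forms of degree $j$ in $(x,t)$ of degree at most
one in $t$. Define $\Y_j$ likewise with $(y,t)$. Then $\X_j\cap\Y_j=0$, and the components
of $\xi$ and $\eta$ are bases of $\X_2$ and $\Y_2$. Note that $H=\xi+\eta$ has rank $n-1$
and is not Bochner rigid, as $P=\xi-\eta$ shows.

\begin{lemma}\label{exc}
\emph{(a)} Let $b$ be a linear form in $\bar z$ with coefficients in $\C[[z]]$. Suppose
$b|z|^2$ is a $\C[[z]]$-linear combination of conjugates of elements of $\X_2+\Y_2$. Then
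$b=Uq$ for some $U\in\C[[z]]$.

\emph{(b)} Let $A\subset\X_2+\Y_2$ be a subspace with $A\cap\X_2=0$. Let $C$ be a form of
degree $j\geq3$ whose derivatives of order $j-2$ lie in $A$. Then $C\in\Y_j$. The same
holds with $\X$ and $\Y$ interchanged.
\end{lemma}
\emph{Proof}.$\;$ (a) Write $b=\sum b'_i\bar x_i+\sum b''_i\bar y_i+\sum b'''_i\bar t_i$.
The coefficients of $\bar t_i^{\,2}$ and $\bar x_i\bar y_l$ in $b|z|^2$ vanish. So
$b'''_i=0$ and $b'_iy_l+b''_lx_i=0$ for all $i,l$. Hence $b'_i=Ux_i$ and $b''_l=-Uy_l$ for
a single series $U$.

(b) No monomial of $C$ is divisible by any $x_iy_l$ or $t_it_l$. Hence $C=C'+C''$ with
$C'\in\X_j$ and $C''\in\Y_j$. The derivatives of order $j-3$ of $\p_{x_i}C=\p_{x_i}C'$
lie in $A\cap\X_2=0$. So $C'$ is independent of $x$, and $C'=0$. $\square$

\section{Bonnet theorem}

By \eqref{gauss}, the condition $q=0$ says that two immersions have the same second
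fundamental form up to a unitary map. We show that the higher fundamental forms then need
no separate attention. The case $r_2=m-n$ is due to Ebenfelt, Huang and Zaitsev
[EHZ1, Theorem 6.1]. For maps between hyperquadrics, the condition $q=0$ is studied in
[HLTX].

\begin{theorem}\label{bonnet}
\emph{(a)} Let $f,g: M\to\Sigma^m$ be CR immersions. Suppose that on a nonempty open set
$q=0$, and both have $r_2<n(n+1)/2$. Then $f$ and $g$ are congruent.

\emph{(b)} Let $\dot Z$ be an infinitesimal CR deformation of a linearly full CR immersion
$f$. Suppose that on a nonempty open set $q=0$ and $r_2<n(n+1)/2$. Then $\dot Z$ is
trivial.
\end{theorem}
\emph{Proof}.$\;$ We work in the given open set, shrink it when necessary, and assume that
the ranks $r_2$ are constant on it.

\emph{Step 1.} Let $\omega$ be the pull back of $\p u$ to $M$, and let $\theta$ be a
contact form. Since $q=0$, $d\omega$ vanishes on $\ker\theta$, so
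$d\omega=\theta\w\tau$ for a 1-form $\tau$. Differentiating gives
$d\theta\w\tau\equiv0\bmod\theta$. As $n\geq2$, this forces $\tau\equiv0\bmod\theta$, and
so $d\omega=0$. Write $\omega=dh$. Then $h$ is a CR function, and we may choose it so that
$u=h+\bar h$ on $M$. A $(1,0)$-form along $M$ is determined by its pull back to $M$, so
$\p h=\p u$ along $M$. Hence $u-h-\bar h$ is divisible by $K^2$. Replace $\tilde Z$ by
$e^{-h}\tilde Z$ in case (a), and $\dot Z$ by $\dot Z-hZ$ in case (b). We obtain
\begin{equation}\label{order}
\tilde K-K=vK^j,\qquad\mbox{respectively}\qquad\dot K=vK^j,
\end{equation}
with $j=3$ and $v$ smooth and real.

\emph{Step 2.} We claim that \eqref{order}, for any $j\geq3$, implies $v=0$ on $M$. Fix
$p$. Since $r_2<n(n+1)/2$, \tb{Lemma \ref{const}} gives an operator
$\sum b_{il}(z)\p_i\p_l$ that annihilates $\phi$ and is nonzero at $0$. Define a linear
functional on formal holomorphic series at $p$ by
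\[ \Lambda\chi=\p_1^{\,j-2}\sum b_{il}(z)\,\p_i\p_l\big(\kappa^{-1}\chi|_S\big)\Big|_{z=0}. \]
It has order exactly $j$, and $\Lambda Z=0$ by \eqref{graph}. On $S\times\bar S$, the
series $vK^j$ equals $v(p)|z|^{2j}$ plus terms of degree greater than $j$ in $z$ or in
$\bar z$. Since $|z|^{2j}$ is positive definite on $S^j\C^n$, we have
$\Lambda\bar\Lambda(vK^j)=c\,v(p)$ with $c>0$.

In case (b) this gives $c\,v(p)=2\,\mathrm{Re}\,\la\Lambda\dot Z,\Lambda Z\ra=0$. In case
(a) it gives $c\,v(p)=\la\Lambda\tilde Z,\Lambda\tilde Z\ra$. Now
$\la\tilde Z,\tilde Z(p)\ra$ vanishes on $S$, so $\Lambda\tilde Z$ is orthogonal to the
null vector $\tilde Z(p)$. Hence $v(p)\geq0$. Interchanging $f$ and $g$ gives $v(p)\leq0$.

This proves the claim. By induction on $j$, the function $\tilde K-K$, respectively
$\dot K$, vanishes to infinite order along an open subset of $M$.

\emph{Step 3.} In case (a), let $G(p)\subset\C^{m+1,1}\oplus\C^{m+1,1}$ be spanned by all
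the vectors $(\p^\beta Z,\p^\beta\tilde Z)(p)$. On a connected open set where its
dimension is maximal, $G$ is a smooth subbundle preserved by differentiation, and so it is
constant. By \emph{Step 2},
$\la\p^\alpha Z,\p^\beta Z\ra=\la\p^\alpha\tilde Z,\p^\beta\tilde Z\ra$ for all
$\alpha,\beta$. Each of the two projections of $G$ contains a subspace of signature
$(n+1,1)$, and is therefore nondegenerate. It follows that $G$ is the graph of an isometry
between them. This extends to some $R\in\mathrm U(m+1,1)$, and $\tilde Z=RZ$ on an open
set. By unique continuation $g=R\circ f$ on $M$.

In case (b), form $G$ from $(Z,\dot Z)$. It is again constant on an open set. Its first
projection is all of $\C^{m+1,1}$, by unique continuation and linear fullness. By
\emph{Step 2}, $\la\p^\alpha\dot Z,\p^\beta Z\ra+\la\p^\alpha Z,\p^\beta\dot Z\ra=0$. So
$G$ is the graph of some $X\in\mathfrak u(m+1,1)$. For the original deformation, the CR
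map $(\dot Z-XZ)\w Z$ vanishes on an open set, hence on $M$. Thus $\dot Z$ is trivial.
$\square$

\section{Rigidity of CR submanifolds}

For a series $a(z,\bar z)$, we denote by $a^{(j)}$ its part of degree $j$ in $\bar z$.

\subsection{CR 1-rigidity}

\begin{theorem}\label{onerig}
Let $f: M\to\Sigma^m$ be a linearly full CR immersion. Suppose that one of the following
holds on some nonempty open subset of $M$:

\emph{(i)} the second fundamental form is Bochner rigid;

\emph{(ii)} the second fundamental form has rank less than $n$.

\noindent Then $f$ is 1-rigid.
\end{theorem}
The submanifolds in [Wa, Theorem 4.1] satisfy $n+\sum_{l\geq2}r_l=m$, so they are linearly
full, and that theorem is contained in case (i). Case (ii) replaces the bounds
$r_l\leq n/2$ for all $l$ in [Wa, Corollary 4.1] by the single bound $r_2<n$.

\begin{corollary}
The circle bundles of \tb{Example \ref{grass}} are 1-rigid for all $a\geq b\geq2$.
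\end{corollary}

\emph{Proof of Theorem \ref{onerig}.}$\;$ By \tb{Theorem \ref{bonnet}} it suffices to show
that any infinitesimal CR deformation has $q=0$ on the open set. In case (i) this follows
from \eqref{gauss}.

In case (ii) suppose otherwise, and choose $p$ with $q_p\neq0$ near which $r_2$ is
constant. Split $T^\perp$ orthogonally so that $\phi=(\phi',\phi'')$, where
$\phi'=H+O(3)$, the $r_2$ components of $H$ are linearly independent, and $\phi''=O(3)$.
Write correspondingly $\dot\phi=(\dot\phi',\dot\phi'')$ with $\dot\phi'=P+O(3)$. Then
$\gamma(H,P)=q|z|^2$ has fewer than $n$ eigenvalues of each sign. By
\tb{Lemma \ref{sign}}, after scaling $\dot Z$,
\[ \gamma(H,P)=|\xi|^2-|\eta|^2 . \]
Comparing coefficients of the monomials in $\bar z$, we see that the components of $H$ and
$P$ span a space containing $\X_2+\Y_2$. There are at most $2n-2$ of them, so $r_2=n-1$
and they form a basis of $\X_2+\Y_2$.

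Let $A$ be the span of the components of $H$. On $x=0$ the form $\gamma(H,P)$ has $n-1$
negative eigenvalues, so $H|_{x=0}$ still has rank $n-1$. Hence $A\cap\X_2=0$. Similarly
$A\cap\Y_2=0$. By \tb{Lemma \ref{const}}(a) and \tb{Lemma \ref{exc}}(b), the lowest term
of a nonzero component of $\phi''$ would lie in some $\X_j\cap\Y_j=0$. So $\phi''=0$.

The part of \eqref{dsegre} of degree 2 in $\bar z$ is now
\[ \la\dot\phi',H\ra+\la\phi',P\ra=\dot a^{(1)}|z|^2 . \]
By \tb{Lemma \ref{exc}}(a), $\dot a^{(1)}=Uq$, and $U(0)=1$. The right hand side is thus
$U\gamma(H,P)$, and linear independence gives $\phi'=UH$, $\dot\phi'=UP$. Equation
\eqref{dsegre} becomes
\[ |U|^2q\,|z|^2=\dot a\,(|z|^2+|U|^2|H|^2). \]
So $|z|^2$ divides $\dot a\,|U|^2|H|^2$, and hence its lowest term $q|H|^2$. But $|z|^2$
is irreducible, does not divide $q$, and does not divide $|H|^2$ by \eqref{huang}. This is
a contradiction. $\square$

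\subsection{Local rigidity}

\begin{theorem}\label{local}
Let $f_0: M\to\Sigma^m$ be a CR immersion whose second fundamental form at one point $p$
is Bochner rigid, of rank $r$. Then the 2-jet of $f_0$ at $p$ has an open neighborhood
$\mathcal U\subset J^2(M,\Sigma^m)$ with the following property. Let $f,g: M\to\Sigma^m$
be CR immersions for a common CR structure on $M$, possibly different from the given one.
If their 2-jets at $p$ lie in $\mathcal U$, and both have $r_2\leq r$ near $p$, then $f$
and $g$ are congruent.
\end{theorem}
The proof combines the averaging argument of [Wa, Theorem 4.2] with
\tb{Theorem \ref{bonnet}}.

\emph{Proof}.$\;$ For the lift $(1,f)$, the space $V$ and its metric depend continuously
on the 1-jet of $f$. In any chart, $F^2(v,v')$ is the class of $d^2f(v,v')$ in
$\C^{m+1}/df(\C TM)\simeq f^\perp/df(V)$. So $|F^2|^2$ depends continuously on the 2-jet.

We claim that for small $\mathcal U$ we have $q=0$ at every point where both 2-jets lie in
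$\mathcal U$ and both ranks are at most $r$. Otherwise there is a sequence of
counterexamples whose 2-jets tend to that of $f_0$ at $p$. Choose convergent unitary
frames of $V$. Then \eqref{gauss} reads $|H_2|^2-|H_1|^2=q|z|^2$, where $H_1,H_2$ are
$\C^r$-valued, and $|H_1|^2,|H_2|^2$ tend to $|H|^2$ for a $\C^r$-valued Bochner rigid
form $H$ of rank $r$. After passing to a subsequence and applying unitary maps of $\C^r$,
both $H_1$ and $H_2$ tend to $H$. Then $H_1+H_2$ eventually has rank $r$ and is Bochner
rigid. Since
\[ \gamma(H_1+H_2,\,H_2-H_1)=2q\,|z|^2, \]
we get $q=0$, which proves the claim.

Thus $q=0$ near $p$ for $f,g$ as in the statement. Since $r<n(n+1)/2$,
\tb{Theorem \ref{bonnet}} applies. $\square$

\subsection{Global rigidity}

\begin{theorem}\label{main}
Let $f: M\to\Sigma^m$ and $g: M\to\Sigma^{m'}$ be CR immersions, where $M$ has CR
dimension $n\geq2$. Suppose that on some nonempty open subset of $M$ both second
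fundamental forms have rank less than $n$. Then $f$ and $g$ are congruent.
\end{theorem}

\begin{corollary}\label{codim}
If $m<2n$, any two CR immersions $M\to\Sigma^m$ are congruent. In particular, a connected
strictly pseudoconvex hypersurface in $\C^3$ has at most one CR immersion into $S^7$, up
to automorphisms of $S^7$.
\end{corollary}

\begin{corollary}
Let $M,M'\subset\Sigma^m$ be CR submanifolds of CR dimension $n$ with $r_2<n$. Then every
CR diffeomorphism between connected open pieces of $M$ and $M'$ is the restriction of an
automorphism of $\Sigma^m$.
\end{corollary}

\emph{Proof of Theorem \ref{main}.}$\;$ By \tb{Theorem \ref{bonnet}} it suffices to show
that $q=0$ on the open set. Suppose not. Choose a point $p$ in it with $q_p\neq0$, near
which $r_2$ and $\nu$ are constant for both maps. By \eqref{gauss} and
\tb{Lemma \ref{sign}}, after multiplying the lifts by a constant, we have \eqref{segre}
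with $q=|x|^2-|y|^2$. From now on we allow separate unitary transformations of the targets
of $\phi$ and $\psi$.

\emph{Step 1. The terms of degree 2 in $\bar z$.}
Write $\phi=(\phi',\phi'')$, where $\phi'=H+O(3)$, the components of $H$ are linearly
independent, and $\phi''=O(3)$. Write $\psi=(\psi',\psi'')$ with $\psi'=\tilde H+O(3)$ in
the same way. Let $A$ and $B$ be the spans of the components of $H$ and $\tilde H$. We have
\begin{equation}\label{g2}
|\tilde H|^2-|H|^2=|\xi|^2-|\eta|^2 .
\end{equation}
So $A+B\supset\X_2+\Y_2$. Counting dimensions, $\dim A=\dim B=n-1$ and
$A\oplus B=\X_2\oplus\Y_2$. On $x=0$ we have $|H|^2=|\tilde H|^2+|\eta|^2$, so $H|_{x=0}$
has rank $n-1$. Hence $A\cap\X_2=0$, and likewise $B\cap\Y_2=0$.

The part of \eqref{segre} of degree 2 in $\bar z$ is
\[ \la\psi',\tilde H\ra-\la\phi',H\ra=a^{(1)}|z|^2 . \]
By \tb{Lemma \ref{exc}}(a), $a^{(1)}=Uq$, and $U(0)=1$. The right hand side is then
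$U(|\tilde H|^2-|H|^2)$, and linear independence gives
\begin{equation}\label{U}
\phi'=UH,\qquad\psi'=U\tilde H .
\end{equation}
Dividing $z,\phi,\psi$ by $1+\sum c_jz_j$ multiplies $U$ by this factor. We use this
freedom to arrange $U=1+O(2)$.

\emph{Step 2. The terms of degree 3 in $\bar z$.}
The map $z\mapsto U(z)z$ is a formal change of coordinates tangent to the identity. Define
$\alpha,\beta=O(3)$ by
\begin{equation}\label{ab}
\alpha(Uz)=U\phi''(z),\qquad\beta(Uz)=U\psi''(z).
\end{equation}
Multiply \eqref{segre} by $|U|^2$ and express it in the variable $Uz$. Calling this
variable $z$ again, we find
\begin{equation}\label{flat}
\tilde N=\hat aN,\qquad N=|z|^2+|H|^2+|\alpha|^2,\qquad
\tilde N=|z|^2+|\tilde H|^2+|\beta|^2,
\end{equation}
with $\hat a(z,0)=1$. The substitution \eqref{ab} does not change lowest terms. So
\tb{Lemma \ref{const}}(a) and \tb{Lemma \ref{exc}}(b) give:
\begin{itemize}
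\item[$(*)$] The lowest term of a nonzero linear combination of components of $\alpha$
lies in some $\Y_j$. For $\beta$ it lies in some $\X_j$.
\end{itemize}
The part of \eqref{flat} of degree 2 in $\bar z$ gives $\hat a^{(1)}=q$. The part of
degree 3 is then
\begin{equation}\label{cubic}
\la\beta,\beta_3\ra-\la\alpha,\alpha_3\ra=q\,|H|^2+\hat a^{(2)}|z|^2 .
\end{equation}
If both codimensions are less than $n$, then $\alpha$ and $\beta$ are absent, and
\eqref{cubic} contradicts \eqref{huang}. This already proves \tb{Corollary \ref{codim}}.

\emph{Step 3. We may take $H=\eta$ and $\tilde H=\xi$.}
Write $H=H'+H''$, where the components of $H'$ lie in $\X_2$ and those of $H''$ in $\Y_2$.
By \eqref{cubic},
\[ |\beta_3|^2-|\alpha_3|^2\equiv q\,|H|^2\mod|z|^2 . \]
Give a monomial the weight $(\deg_x-\deg_{\bar x},\ \deg_y-\deg_{\bar y})$. Then $q$ and
$|z|^2$ have weight $(0,0)$. Collect the terms whose first weight is positive and whose
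second weight is negative. By $(*)$ there are none on the left, and on the right we get
$q\la H',H''\ra$. So $|z|^2$ divides $\la H',H''\ra$. This polynomial does not contain the
variables $y$, hence it is zero. The components of $H''$ are linearly independent, because
$A\cap\X_2=0$. Therefore $H'=0$ and $A=\Y_2$.

Since $|\tilde H|^2\equiv|H|^2\bmod|z|^2$, the same argument gives $B=\X_2$. Now
\eqref{g2} splits into $|H|^2=|\eta|^2$ and $|\tilde H|^2=|\xi|^2$. After unitary
transformations, $H=\eta$ and $\tilde H=\xi$.

\emph{Step 4. The case $k=1$, $n\geq3$.}
We show by induction on $j\geq2$ that, after unitary transformations,
\begin{equation}\label{tower}
(\eta,\alpha)=(\eta,\,y\eta,\dots,y^{j-2}\eta,\ \alpha'),\qquad
(\xi,\beta)=(\xi,\,x\xi,\dots,x^{j-2}\xi,\ \beta'),
\end{equation}
with $\alpha',\beta'=O(j+1)$. This is absurd for large $j$, because $\alpha$ has finitely
many components.

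For $j=2$ there is nothing to prove. Assume \eqref{tower}. Using
$|\eta|^2=|y|^2(|y|^2+|t|^2)$ and the corresponding formula for $\xi$, we compute
\begin{align*}
(1-|y|^2)\,N&=|z|^2-|xy|^2-|y^{j-1}\eta|^2+(1-|y|^2)\,|\alpha'|^2,\\
(1-|x|^2)\,\tilde N&=|z|^2-|xy|^2-|x^{j-1}\xi|^2+(1-|x|^2)\,|\beta'|^2 .
\end{align*}
The difference is a multiple of $N$ and has no terms of degree at most $j$ in $\bar z$.
The part of $N$ of lowest degree in $\bar z$ is $|z|^2$. So the part of the difference of
degree $j+1$ in $\bar z$ is a multiple of $|z|^2$:
\begin{equation}\label{step}
\la\beta',\beta'_{j+1}\ra-|x^{j-1}\xi|^2\;\equiv\;
\la\alpha',\alpha'_{j+1}\ra-|y^{j-1}\eta|^2\mod|z|^2 .
\end{equation}
By $(*)$, the left hand side is $\bar x^j\ell_1$ and the right hand side is
$\bar y^j\ell_2$. Here $\ell_1$ is a linear form in $(\bar x,\bar t)$ and $\ell_2$ is a
linear form in $(\bar y,\bar t)$, with coefficients in $\C[[z]]$.

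Work over the fraction field of $\C[[z]]$, and restrict $\bar z$ to the hyperplane
$\sum z_i\bar z_i=0$. Since $n\geq3$, the linear forms $\bar x$ and $\bar y$ are
independent on it. As $j\geq2$, the equation $\bar x^j\ell_1=\bar y^j\ell_2$ forces
$\ell_1$ and $\ell_2$ to vanish on the hyperplane. They are thus multiples of $|z|^2$.
But $\ell_1$ does not contain $\bar y$, and $\ell_2$ does not contain $\bar x$. So
$\ell_1=\ell_2=0$, and both sides of \eqref{step} are zero.

In particular $\la\alpha',\alpha'_{j+1}\ra=|y^{j-1}\eta|^2$. The part of degree $j+1$ in
$z$ shows that $\alpha'_{j+1}=(y^{j-1}\eta,0)$ after a unitary transformation. The full
equation then shows that the first $n-1$ components of $\alpha'$ are exactly
$y^{j-1}\eta$. The remaining ones are $O(j+2)$. The same applies to $\beta'$, and the
induction is complete. This case is therefore impossible.

\emph{Step 5. In the remaining cases, $U=1$.}
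We are left with $n=2k$ and $k=1,2$, so there are no variables $t$. We return to the
series $\phi,\psi$ of \emph{Step 1}. Since $\phi_2=(\eta,0)$ is independent of $x$,
\tb{Lemma \ref{const}}(b) provides, after taking linear combinations over $\C[[z]]$,
vector fields
\[ D_i=\p_{x_i}+\sum_lc_{il}(z)\,\p_{y_l},\qquad c_{il}(0)=0, \]
that annihilate all first derivatives of $\phi$. By \eqref{U}, each $Uy_l^2$ is a
component of $\phi$.

Suppose $U=1+U_d+O(d+1)$ with $U_d\neq0$ and $d\geq2$. Let $\p$ be a coordinate vector
field other than $\p_{y_l}$. The part of degree $d$ of $D_i\,\p(Uy_l^2)=0$ gives
\begin{equation}\label{second}
\p_{x_i}\p\,U_d=0 .
\end{equation}
From $D_i\,\p_{y_l}(Uy_l^2)=0$ we get
\begin{equation}\label{c}
c_{il}=-\tfrac12\,\p_{x_i}\p_{y_l}(U_d\,y_l^2)+O(d+1).
\end{equation}
Using $\psi$, we obtain the same statements with $x$ and $y$ interchanged. When $k=2$, the
equations \eqref{second} and their counterparts say that all second derivatives of $U_d$
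vanish, a contradiction.

When $k=1$ they give $U_d=\epsilon xy$ with $\epsilon\neq0$. By \eqref{c},
\[ D_1=\p_x+\big(-\tfrac32\epsilon y^2+O(3)\big)\p_y . \]
By $(*)$, $\alpha_3=y^3v$ and $\beta_3=x^3\tilde v$ for constant vectors $v,\tilde v$.
Substituting $(\bar x,\bar y)=(y,-x)$ in \eqref{cubic} gives
\[ x^3\la\alpha,v\ra+y^3\la\beta,\tilde v\ra=2x^3y^3 . \]
Put $\chi=\la\phi'',v\ra$ and $\tilde\chi=\la\psi'',\tilde v\ra$. Replacing $z$ by $Uz$
and using \eqref{ab}, we get
\[ x^3\chi+y^3\tilde\chi=2\,U^2x^3y^3 . \]
Let $\chi_{ij}$ be the coefficient of $x^iy^j$ in $\chi$, and likewise for $\tilde\chi$.
The coefficients of $x^3y^3$ and $x^4y^4$ in the last equation are
\[ \chi_{03}+\tilde\chi_{30}=2,\qquad\chi_{14}+\tilde\chi_{41}=4\epsilon . \]
On the other hand $\chi=O(3)$ and $D_1\p_y\chi=0$. The coefficient of $y^3$ in this
equation gives $4\chi_{14}=9\epsilon\chi_{03}$. Symmetrically
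$4\tilde\chi_{41}=9\epsilon\tilde\chi_{30}$. Adding the two, we find
$16\epsilon=18\epsilon$, a contradiction. Hence $U=1$.

\emph{Step 6. Conclusion.}
Now $D_i\,\p_{y_l}(y_l^2)=0$ gives $D_i=\p_{x_i}$. So $\phi$ depends only on $y$, and
similarly $\psi$ depends only on $x$. By \eqref{segre}, the series
\[ N=|z|^2+|\phi(y)|^2,\qquad\tilde N=|z|^2+|\psi(x)|^2 \]
generate the same ideal $J\subset\C[[z,\bar z]]$. The lowest term of a nonzero element of
$J$ is divisible by $|z|^2$. So $J$ contains no nonzero series in $(x,\bar x)$ alone, and
none in $(y,\bar y)$ alone.

A unitary transformation $R$ of the variables $x$ preserves $N$, and hence $J$. Thus
$|\psi(Rx)|^2-|\psi(x)|^2$ lies in $J$, and so it vanishes. It follows that $|\psi|^2$ is
a power series in $|x|^2$. Its coefficient matrix has finite rank, since $\psi$ has
finitely many components, so it is a polynomial in $|x|^2$. The same holds for $|\phi|^2$
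with $y$ in place of $x$. We obtain
\[ N=|x|^2+\Phi(|y|^2),\qquad\tilde N=|y|^2+\Psi(|x|^2), \]
where $\Phi$ and $\Psi$ are polynomials of the form $s+s^2+\cdots$. Since
$|x|^2\equiv-\Phi(|y|^2)\bmod J$, the series
\[ |y|^2+\Psi\big(-\Phi(|y|^2)\big) \]
lies in $J$, and must vanish. But it is a polynomial of degree at least 4 in $|y|^2$.
This contradiction completes the proof. $\square$

\section{Whitney submanifold and other examples}

The following examples show that the hypotheses in \tb{Section 4} cannot be dropped.
In each of them $n\geq2$ is arbitrary. Recall that $q\neq0$ rules out congruence, and also
triviality.

\begin{example}
The bound $n$ in \tb{Theorem \ref{onerig}}, \tb{Theorem \ref{main}} and
\tb{Corollary \ref{codim}} is optimal.
\end{example}
This is the well known role of the Whitney map [EHZ1][Wa]. Write
$z=(z_0,z')\in\C\times\C^n$. The map $(z',z_0z):\Sigma^n\to\Sigma^{2n}$ is linearly full,
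has codimension $n$, and has $K=(1+|z_0|^2)(|z|^2-1)$. Compared with the linear embedding
it has $u=\log(1+|z_0|^2)$, so $q\neq0$. Rotating the source in the $(z_0,z_1)$-plane
gives a deformation with $u=2\,\mathrm{Re}(z_1\bar z_0)/(1+|z_0|^2)$. Here $q\neq0$ at the
points where $z_0=z_1=0$.

\begin{example}
There is a nonspherical $M$ with two noncongruent CR immersions into $\Sigma^{2n}$.
\end{example}
Fix $0<c<1$. For $w\in\C$ near $0$ put
\[ \mu(w)=\Big(\frac{c+w^2}{1+cw^2}\Big)^{1/2},\qquad h(w)=\frac{\sqrt{1-c^2}}{1+cw^2}, \]
so that $1-|\mu|^4=|h|^2(1-|w|^4)$. For $(z,w)\in\C^n\times\C$ let
\[ f=(z,\ \mu z,\ w),\qquad g=(hz,\ hwz,\ \mu). \]
Then
\[ (1+|\mu|^2)(|g|^2-1)=|h|^2(1+|w|^2)(|f|^2-1). \]
Let $M$ be a small neighborhood, in the hypersurface $|f|^2=1$, of a point $p$ with $w=0$.
Both maps immerse $M$ in $\Sigma^{2n}$. Since $\mu'(0)=0$, we have $\p_w\in V_p$ and
$q_p=|dw|^2\neq0$. Since $\mu''(0)\neq0$, the second fundamental form of $f$ at $p$ is a
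nonzero multiple of $dw^2$, and has rank one. If $M$ were spherical near $p$, it would
have a local immersion with $F^2=0$. Comparing $f$ with it in \eqref{gauss} would
contradict \eqref{huang}.

\begin{example}
Linear fullness is needed in \tb{Theorem \ref{onerig}}, and the bound $r_2\leq r$ is
needed in \tb{Theorem \ref{local}}.
\end{example}
Consider D'Angelo's family [DA]
\[ f_s=(z',\ z_0\cos s,\ z_0z\sin s):\ \Sigma^n\to\Sigma^{2n+1}. \]
The map $f_0$ is linear, so $F^2=0$ is Bochner rigid. For the pair $f_0,f_s$ we have
$u=\log(1+|z_0|^2\sin^2s)$, so $f_s$ is not congruent to $f_0$ for small $s\neq0$. The
last $n+1$ components of the velocity at $s=0$ are $z_0z$. For a trivial deformation of
$f_0$ they would be affine functions of $z$.

\begin{example}
\tb{Theorem \ref{main}} fails for immersions into the unit sphere of $\ell^2$.
\end{example}
Let $M\subset\C\times\C\times\C^{n-1}$ be given by $|t|^2=(1-|x|^2)(1-|y|^2)$ with
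$|x|,|y|<1$. Put $e(y)=(1,y,y^2,\dots)$ and
\[ f=(x,\ t\otimes e(y)),\qquad g=(y,\ t\otimes e(x)). \]
Both maps send $M$ to the unit sphere. Here $e^u=(1-|y|^2)/(1-|x|^2)$, so
$q=|dx|^2-|dy|^2\neq0$ at the points where $x=y=0$. The second derivatives of $f$ lie in
the $n$-dimensional space spanned by $\C^{n-1}\otimes e'(y)$ and $t\otimes e''(y)$. This
space contains the nonzero first derivative $t\otimes e'(y)$. So $r_2\leq n-1$ for $f$,
and by symmetry for $g$.

\section{Proof of Example \ref{grass}}

The fundamental forms of the circle bundle are those of the underlying projective variety
[Wa, Section 6]. For the Pl\"ucker embedding, $V$ is the space of $a\times b$ matrices,
and the components of $H=F^l$ span the same space as the $l\times l$ minors [LM]. We may
assume $2\leq l\leq b$, since $F^l=0$ for $l>b$.

Suppose $\gamma(H,P)=Q\,|z|^2$, where $Q$ has bidegree $(l-1,l-1)$. Polarizing,
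\[ \la H(z),P(\zeta)\ra+\la P(z),H(\zeta)\ra=Q(z,\bar\zeta)\,\la z,\zeta\ra . \]
Let $\mathcal D$ be the variety of matrices of rank less than $l$. The left hand side
vanishes for $z,\zeta\in\mathcal D$. The variety $\mathcal D\times\bar{\mathcal D}$ is
irreducible, and $\la z,\zeta\ra$ is not identically zero on it. Hence $Q$ vanishes on
$\mathcal D\times\bar{\mathcal D}$.

Every matrix with at most $l-1$ nonzero entries lies in $\mathcal D$, and a monomial of
degree $l-1$ involves at most $l-1$ entries. So no nonzero form of degree $l-1$ vanishes
on $\mathcal D$. Applying this in $z$ and then in $\bar\zeta$, we conclude that $Q=0$.
$\square$

\vspace{2pc}

\begin{center}
\tb{\large References}
\end{center}

\noindent [BER] Baouendi, M. S.; Ebenfelt, P.; Rothschild, L. P.,
\emph{Real submanifolds in complex space and their mappings},
Princeton Mathematical Series 47 (1999)

\noindent [DA] D'Angelo, J. P., Proper holomorphic maps between balls of different
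dimensions, Michigan Math. J. 35 (1988), 83--90

\noindent [Eb] Ebenfelt, P., Partial rigidity of degenerate CR embeddings into spheres,
arXiv:1208.2731

\noindent [EHZ1] Ebenfelt, P.; Huang, X.; Zaitsev, D., Rigidity of CR-immersions into
spheres, Comm. Anal. Geom. 12 (2004), 631--670

\noindent [EHZ2] \underline{\quad\quad}, The equivalence problem and rigidity for
hypersurfaces embedded into hyperquadrics, Amer. J. Math. 127 (2005), 169--191

\noindent [EM] Ebenfelt, P.; Minor, A., On CR embeddings of strictly pseudoconvex
hypersurfaces into spheres in low dimensions, Trans. Amer. Math. Soc. 366 (2014),
5693--5706

\noindent [Fa] Faran, J. J., The linearity of proper holomorphic maps between balls in the
low codimension case, J. Differential Geom. 24 (1986), 15--17

\noindent [GH] Griffiths, P.; Harris, J., Algebraic geometry and local differential
geometry, Ann. Sci. \'Ecole Norm. Sup. (4) 12 (1979), 355--452

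\noindent [Hu1] Huang, X., On a linearity problem for proper holomorphic maps between
balls in complex spaces of different dimensions, J. Differential Geom. 51 (1999), 13--33

\noindent [Hu2] \underline{\quad\quad}, On a semi-rigidity property for holomorphic maps,
Asian J. Math. 7 (2003), 463--492

\noindent [HJ] Huang, X.; Ji, S., Mapping $\mathbf B^n$ into $\mathbf B^{2n-1}$,
Invent. Math. 145 (2001), 219--250

\noindent [HLTX] Huang, X.; Lu, J.; Tang, X.; Xiao, M., Boundary characterization of
holomorphic isometric embeddings between indefinite hyperbolic spaces,
Adv. Math. 374 (2020), 107388

\noindent [JY] Ji, S.; Yuan, Y., Flatness of CR submanifolds in a sphere, arXiv:0911.0340

\noindent [LS] Lamel, B.; Son, D. N., The CR Ahlfors derivative and a new invariant for
spherically equivalent CR maps, arXiv:1907.00834

\noindent [LM] Landsberg, J. M.; Manivel, L., On the projective geometry of rational
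homogeneous varieties, Comment. Math. Helv. 78 (2003), 65--100

\noindent [Wa] Wang, S. H., 1-rigidity of CR submanifolds in spheres, arXiv:math/0506134

\noindent [WYZ] Wang, Z.; Yue, C.; Zhou, X., A proof of Ebenfelt's weak SOS conjecture,
arXiv:2609.27665

\noindent [We] Webster, S. M., The rigidity of C-R hypersurfaces in a sphere,
Indiana Univ. Math. J. 28 (1979), 405--416

\end{document}
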